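\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage[hidelinks]{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cM}{\mathcal M}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fn}{\mathfrak n}
\newcommand{\bg}{\mathbf g}
\newcommand{\bF}{\mathbf F}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\lk}{lk}
\DeclareMathOperator{\inte}{int}
\DeclareMathOperator{\Emb}{Emb}
\DeclareMathOperator{\Diff}{Diff}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{oqn}[thm]{Question}

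\title[Many minimal surfaces of each genus in 3-spheres]{Many minimal surfaces of each genus in 3-spheres of positive Ricci curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For each $g\geq 2$ we construct a family of singular surfaces in the 3-sphere whose genus $g$ part keeps a Lusternik--Schnirelmann complexity of order $g$ under every deformation by isotopies and neck-pinches.

It follows that a Riemannian 3-sphere of positive Ricci curvature has at least $g+3$ embedded minimal surfaces of genus $g$, and that at least $g+2$ of them have area strictly below twice the first Simon--Smith width.
\end{abstract}
\maketitle

\section{Introduction}

The topology of a space of embedded surfaces predicts how many minimal surfaces it should contain. In $S^3$, the embedded spheres have the homotopy type of $\RP^3$ \cite{Hat83}, and the unknotted tori that of $\RP^2\times\RP^2$ \cite{JM13}. Lusternik--Schnirelmann theory then suggests four minimal spheres and five minimal tori, the numbers conjectured by Yau and by White. For genus $g\geq2$ a prediction is harder to make. Necks may pinch, so a family that is non-trivial among smooth surfaces can still slide off to lower genus. One has to decide how much topology cannot escape in this way. We show that the amount grows at least linearly with $g$.

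We work in the setting of Chu--Li \cite{CL24} and Chu--Li--Wang \cite{CLW25}, recalled in \S\ref{sect:prelim}. Let $\cS_{\leq g}$ be the set of separating surfaces in $S^3$ of genus at most $g$ with finitely many singular points, and write $\fg$ for the genus. Let $\cM_g$ be the space of smooth closed connected embedded surfaces of genus $g$ in $S^3$. We call a map \emph{null-homotopic} if it is homotopic to a locally constant map.

\begin{thm}\label{thm:topo}
For every $g\geq2$ there is a Simon--Smith family $\Psi:X\to\cS_{\leq g}$, whose members of genus $g$ all lie in $\cM_g$, with the following property. If $\Psi'$ is obtained from $\Psi$ by a deformation via pinch-off processes, then
\[
\{z\in X:\fg(\Psi'(z))=g\}
\]
cannot be covered by fewer than $g+3$ open sets on each of which $\Psi$ is a null-homotopic map into $\cM_g$.
\end{thm}

Chu \cite[Theorem 1.1]{Chu25} constructed a family for which the displayed set is always non-empty. Combined with the min-max theory of Chu--Li--Wang \cite{CLW25,CLW26}, our construction gives the following. Here $\sigma_1$ is the first Simon--Smith width, which in positive Ricci curvature is the least area of an embedded minimal sphere.

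\begin{thm}\label{thm:minimal}
Let $(S^3,\bg)$ have positive Ricci curvature and let $g\geq2$. Then $(S^3,\bg)$ contains at least $g+3$ distinct closed embedded minimal surfaces of genus $g$. At least $g+2$ such surfaces have area strictly less than $2\sigma_1(S^3,\bg)$.
\end{thm}

The main theorem of \cite{Chu25} gives one surface of genus $g$, with area at most $2\sigma_1$. (Independent existence results of Ketover are reported there.) The factor $2$ cannot be lowered uniformly in $g$: in the round sphere, the least area of a minimal surface of genus $g$ tends to $8\pi$ \cite{KLS10}.

Let $\fn_g$ be the largest number such that every 3-sphere of positive Ricci curvature has at least $\fn_g$ embedded minimal surfaces of genus $g$. Chu asked for its value and its growth \cite[Question 1.3]{Chu25}. Wang--Zhou \cite{WZ23} proved the sharp bound $\fn_0\geq4$, Chu--Li \cite{CL24} proved $\fn_1\geq5$ (see also \cite{LW24}), and Chu--Li--Wang \cite{CLW26} proved $\fn_2\geq4$. For $g\geq3$, the best earlier bound that we know of is Chu's $\fn_g\geq1$. Theorem \ref{thm:minimal} gives
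\[
\fn_g\geq g+3\qquad(g\geq2).
\]
This improves the known bound for each $g\geq2$ and shows that $\fn_g\to\infty$.

The surfaces in our family are doublings of a sphere. This choice was suggested by the minimal doublings of Kapouleas \cite{Kap17}, Karpukhin--Kusner--McGrath--Stern \cite{KKMS24} and Chu--Stern \cite{CSt25}, which concern round or generic metrics.

\subsection{Further directions}
We do not know whether $\fn_g/g$ is bounded. Also, Theorem \ref{thm:minimal} counts surfaces as subsets, so it says nothing new about the round metric. There the number of congruence classes of genus $g$ and area below $8\pi$ grows at least linearly \cite{KKMS24}. The torus $T^{g-2}$ in our proof suggests the following, which we do not prove.

\begin{oqn}
Does the round 3-sphere contain $g-1$ pairwise non-congruent embedded minimal surfaces of genus $g$ and area less than $8\pi$?
\end{oqn}

\subsection{Sketch of proof for Theorem \ref{thm:topo}}
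A typical member of $\Psi$ consists of two parallel spheres joined by $g+1$ necks. Two necks belong to a 5-sweepout parametrized by $\RP^5$. The other $g-1$ have arbitrary sizes and arbitrary positions on the sphere, so they can braid around each other. By contrast, the handles in \cite{Chu25} lie along a circle. As in \cite{CLW26}, we also rotate the whole family by $SO(4)$.

We borrow two ideas from \cite{Chu25}. The 5-sweepout prevents a total collapse to genus $0$. And the genus left after a pinch-off process can be read from the 1-cycles in the complement that survive it, a notion going back to Chu--Sun \cite{CSu23}. We measure the survival of inside cycles by functions $\alpha_1,\dots,\alpha_g$ on $X$, and that of outside cycles by $\beta_1,\dots,\beta_g$. Roughly speaking, where all the $\alpha_k$ agree and all the $\beta_k$ agree, the final genus is $0$ or $g$.

We solve these $2g-2$ equations by the Poincar\'e--Miranda argument, using the size and one position coordinate of each free neck. The remaining position coordinates are angles. Hence the solutions of genus $g$ carry the cohomology of $SO(4)\times T^{g-2}$, which has cup-length $g+2$. Classical theorems of Artin and Earle--Eells show that this cohomology vanishes wherever $\Psi$ is null-homotopic.

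\subsection{Sketch of proof for Theorem \ref{thm:minimal}}
Min-max theory covers the surviving genus $g$ part by one set for each minimal surface $\Gamma$ of genus $g$. On that set, the family can be deformed close to $\Gamma$ without losing genus. The deformation passes through singular surfaces, and the closeness is only measure-theoretic. Using Hatcher's theorem on spaces of incompressible surfaces, we convert it into a null-homotopy in $\cM_g$.

For the area bound we place the two sheets along the optimal foliation of Haslhofer--Ketover \cite{HK19}, as in \cite{Chu25}. Only $SO(3)$ preserves the leaves, which costs one surface. The inequality is made strict with the logarithmic cut-off from the catenoid estimate of Ketover--Marques--Neves \cite{KMN20}.

\subsection{Organization}
The quoted results are collected in \S\ref{sect:prelim}. In \S\ref{sect:descent} we state two facts about pinch-off processes. The main theorems are proved in \S\ref{sect:topo} and \S\ref{sect:minimal}, assuming three statements whose proofs occupy \S\ref{sect:family}, \S\ref{sect:braid} and \S\ref{sect:smooth}.

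\section{Preliminaries}\label{sect:prelim}

Chains, (co)homology and linking numbers have $\Z_2$-coefficients. Complexes are finite and are subdivided when needed.

\subsection{Surfaces with singularities}
We use the definitions of \cite[\S2]{Chu25}.

\begin{defn}
A \emph{punctate surface} is a closed, possibly empty set $S\subset S^3$ of finite area with two properties. Away from a finite set, it is a smooth orientable embedded surface. After its isolated points are removed, it is the common boundary of two disjoint open sets that fill its complement, called its \emph{sides}. Its genus $\fg(S)$ is the supremum of the genera of the compact subsurfaces of its smooth part.

A \emph{Simon--Smith family} $\Phi$ assigns a punctate surface to each point of a complex $X$, so that:
\begin{enumerate}
\item the area of $\Phi(z)$ is continuous in $z$;
\item $\{(z,p):p\in\Phi(z)\}$ is closed in $X\times S^3$;
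\item there are finite sets $P(z)\subset\Phi(z)$ of bounded cardinality, off which $\Phi(z)$ is smooth, such that $\Phi(z')\to\Phi(z)$ smoothly on compact subsets of $S^3\setminus P(z)$ as $z'\to z$.
\end{enumerate}
\end{defn}

Such a family is continuous in the $\bF$-metric on mod 2 cycles, which is the sum of the flat and varifold distances. Its genus is lower semicontinuous.

A \emph{pinch-off process} is a path of punctate surfaces that moves by isotopy except at finitely many points of spacetime. At each of these, either a neck pinches to a double cone, which may then split into two discs, or some components shrink to a point; see \cite[Definition 2.4]{Chu25}. The genus does not increase along it. A \emph{deformation via pinch-off processes} of $\Phi$ is a Simon--Smith family $H$ on $[0,1]\times X$ such that $H(0,\cdot)=\Phi$ and each $H(\cdot,z)$ is a pinch-off process.

\subsection{Sweepouts}
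For a Simon--Smith family $\Phi$ on $X$, let $\lambda\in H^1(X)$ be the pullback of the generator of $H^1$ of the space of mod 2 cycles. It is non-zero exactly on the loops along which $\Phi$ is a 1-sweepout, and deformations do not change it.

\begin{prop}[{\cite{CL24,CLW25}; see \cite[Propositions 2.6, 2.11 and \S7]{Chu25}}]\label{prop:five}
The compact set $\{z:\fg(\Phi(z))=0\}$ has an open neighborhood on which $\lambda^5$ vanishes.
\end{prop}

The next result is needed only for the area bound. We state it in the form used in \cite[\S5.2]{Chu25}.\footnote{In \cite{HK19} the last leaves are thin tubes around two trees. Retracting the tubes along the edges gives leaves of small area that end at round points.}

\begin{thm}[{\cite[Theorem 3.1]{HK19}}]\label{thm:foliation}
Let $\bg$ be a metric of positive Ricci curvature on $S^3\subset\R^4$. After $\bg$ is pulled back by a diffeomorphism, $\{x_4=0\}$ is minimal with area $\sigma_1$, and all other level sets of $x_4$ have smaller area.
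\end{thm}

\subsection{From topology to minimal surfaces}
Our min-max input is the following result of Chu--Li--Wang, which rests on the multiplicity one theorem of Wang--Zhou \cite{WZ23}.

\begin{thm}[\cite{CLW25,CLW26}]\label{thm:minmax}
Let $(S^3,\bg)$ have positive Ricci curvature, let $g\geq1$, and let $\Phi:X\to\cS_{\leq g}$ be a Simon--Smith family containing a 1-sweepout. Suppose that the number $m$ of embedded minimal surfaces of genus $g$ and area at most $\max_z\area(\Phi(z))$ is finite. Then there are $\Gamma_1,\dots,\Gamma_m\in\cM_g$ with the following property. For every $r>0$ there are a deformation $H$ of $\Phi$ via pinch-off processes, possibly empty subcomplexes $D_1,\dots,D_m\subset X$, and continuous functions $f_i:D_i\to[0,1]$, such that:
\begin{enumerate}
\item $\fg(H(1,z))<g$ for $z\notin D_1\cup\dots\cup D_m$;
\item for $z\in D_i$, the surface $H(f_i(z),z)$ has genus $g$ and lies within $\bF$-distance $r$ of $\Gamma_i$.
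\end{enumerate}
\end{thm}

This is Theorem 2.3 and Proposition 2.4 of \cite{CLW26}, combined as in \S\S3.2--3.3 there. The proposition perturbs the metric without changing the number of genus $g$ minimal surfaces below the area bound. The $\Gamma_i$ are these surfaces for the perturbed metric. The 1-sweepout ensures that the width is positive.

\subsection{Spaces of smooth surfaces}
Spaces of smooth surfaces and maps have the same weak homotopy type in the $C^k$ topology for all $2\leq k\leq\infty$, and any of these topologies may be used below.

\begin{thm}[{Hatcher, Ivanov; see \cite[Theorem 1 and Step 2 of its proof]{Hat99}}]\label{thm:hatcher}
Let $M$ be a compact connected orientable irreducible 3-manifold with non-empty boundary.
\begin{enumerate}
\item The space of properly embedded discs in $M$ with a given boundary is empty or weakly contractible.
\item Each component of the space of closed connected orientable $\pi_1$-injective surfaces of positive genus in $\inte M$ is weakly contractible.
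\end{enumerate}
\end{thm}

For $S\in\cM_g$, the map $\Emb(S,S^3)\to\cM_g$ is a fibration with fiber $\Diff(S)$. For $g\geq2$ the components of $\Diff(S)$ are contractible \cite{EE69}.

\section{Descent along pinch-off processes}\label{sect:descent}

\subsection{Surviving cycles}
Let $H$ be a deformation of $\Phi$ via pinch-off processes, and put $W_z=\{(\tau,p)\in[0,1]\times S^3:p\notin H(\tau,z)\}$. A 1-cycle $\gamma\subset S^3\setminus\Phi(z)$ \emph{survives at $z$} if $\{0\}\times\gamma$ is homologous in $W_z$ to a cycle in $\{1\}\times S^3$. For a fixed $\gamma$ this is an open condition on $z$, because the homology has compact support and $H$ is a closed family. The next lemma restates results of \cite[\S3]{Chu25}.

\begin{lem}\label{lem:survive}
The genus of $H(1,z)$ is the rank of the linking form between the surviving cycles in one side of $\Phi(z)$ and the surviving cycles in the other.
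\end{lem}

\begin{proof}
The genus of a punctate surface is the rank of the linking form between its two sides \cite[Lemma 3.17]{Chu25}. Every 1-cycle in the complement of $H(1,z)$ is homologous in $W_z$ to a cycle at time $0$ \cite[Proposition 3.9]{Chu25}. Finally, $W_z$ is the disjoint union of two open sets swept out by the two sides. Homologies that start in opposite sides are therefore disjoint in $[0,1]\times S^3$, so they preserve linking numbers.
\end{proof}

\subsection{Families that approach a smooth surface}

\begin{prop}\label{prop:smooth}
Let $g\geq2$ and $\Gamma\in\cM_g$. There is $r>0$ with the following property. Let $\Phi:D\to\cM_g$ be a continuous map on a complex, let $H$ be a deformation of $\Phi$ via pinch-off processes, and let $f:D\to[0,1]$ be continuous. If every $H(f(z),z)$ lies within $\bF$-distance $r$ of $\Gamma$, then $\Phi$ is null-homotopic in $\cM_g$.
\end{prop}

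The proof is in \S\ref{sect:smooth}.

\section{Proof of Theorem \ref{thm:topo}}\label{sect:topo}

Identify $S^3$ minus the poles $(0,0,0,\pm1)$ with $S^2\times\R$ through $(x,t)\mapsto(x,t)/\sqrt{1+t^2}$. Identify $S^2$ with $\C\cup\{\infty\}=\R^2\cup\{\infty\}$ by stereographic projection. Let $G$ be either $SO(4)$ or the subgroup $SO(3)$ that fixes the poles.

\subsection{The family $\Psi$}
The parameter space and its points are
\[
X=G\times\RP^5\times(S^2\times[0,1])^{g-1},\qquad z=(R,a,p_1,\rho_1,\dots,p_{g-1},\rho_{g-1}).
\]
To $a=[a_0:a_1:a_2:a']$, where $a'\in\R^3$, we attach the function
\[
Q_a(x,t)=a_2t^2+a_1t+a_0+a'\cdot x .
\]
When $a_2\neq0$ we write
\[
Q_a/a_2=(t-s)^2-\ell(x),\qquad \ell(x)=c-v\cdot x,\qquad |\ell|=(c^2+|v|^2)^{1/2}.
\]
Then $(s,c,v)$ are coordinates on $\{a_2\neq0\}$. Let $A=\{a_2\neq0,\ |\ell|\leq3\}$. Its closure in $\RP^5$ is $A\cup\{o\}$, where $o=[1:0:0:0]$.

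To keep the singular sets finite, we give different necks different shapes. Let $h(\xi,\eta)=(\eta,\xi+\eta^3)$, a polynomial automorphism of $\R^2$. For $0\leq k\leq g$ let $\varphi_k$ be the iterate $h^{2(g-k)}$. It is a homeomorphism of $S^2$ that fixes $\infty$ and is a diffeomorphism elsewhere, and $\varphi_g$ is the identity.

Suppose $a\in A$. Put $p_0=\infty$, and put $p_g=v/|v|$ if $v\neq0$. With $\chi(u)=\min\{1,\max\{0,u\}\}$, set
\[
u_0=\chi(2-|\ell|),\qquad u_k=\rho_k\,\chi(3-|\ell|)\quad(1\leq k\leq g-1).
\]
Define functions on $S^2\subset\R^3$ by
\[
\ell_k(x)=1-u_k\big(3+\varphi_k(p_k)\cdot\varphi_k(x)\big)\quad(0\leq k\leq g-1),\qquad \ell_g=\ell .
\]
We call $E_k=\{\ell_k<0\}$ the $k$-th \emph{hole}. It is connected, and it contains $p_k$ whenever it is non-empty and $p_k$ is defined. For $k<g$,
\begin{equation}\label{eq:extreme}
E_k=\emptyset\ \text{ if }u_k=0,\qquad E_k=S^2\ \text{ if }u_k>1/2 .
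\end{equation}

A \emph{weight} is a continuous family $(w_z)_{z\in X}$ of smooth positive functions on $S^2$, equal to $1$ for $z$ outside a compact subset of $\{a\in\inte A\}$. Weights other than $1$ are needed only in \S\ref{sect:minimal}. Fix a weight and put $\Omega=S^2\setminus\bigcup_kE_k$ and $f=w_z\ell_0\cdots\ell_g$. For $a\in A$ we define
\begin{equation}\label{eq:inA}
S(z)=\{(x,t):x\in\Omega,\ (t-s)^2=f(x)\}.
\end{equation}

Next choose a continuous $\omega:\RP^5\to[0,1]$ that is supported in $\{a'\neq0\}\setminus\overline A$ and is positive on $\{a_1=a_2=0,\ |a_0|=|a'|\}$. For $a\notin A$ we define
\begin{equation}\label{eq:offA}
S(z)=\Big\{(x,t):Q_a(x,t)+\frac{\omega(a)\,a_0}{1+t^2}=0\Big\},
\end{equation}
with both poles added if $a_2=0$. The two formulas agree where $|\ell|=3$. Finally, let
\[
\Psi(z)=R\,S(z),\qquad X_g=\{z:\fg(\Psi(z))=g\}.
\]

For $a\in A$, the \emph{inside} of $\Psi(z)$ is $R\{x\in\Omega,\ (t-s)^2<f(x)\}$, and the \emph{outside} is the rest of $S^3\setminus\Psi(z)$. Let $m_k$ be the image under $R$ of the closed meridian through $(p_k,0)$, which runs from pole to pole. If $\Psi(z)\neq\emptyset$, call $J\subset\{0,\dots,g\}$ \emph{admissible} when $|J|$ is even and $E_j\neq\emptyset$ for all $j\in J$. In that case $p_j$ is defined for all $j\in J$, and $\delta_J=\sum_{j\in J}m_j$ is a 1-cycle in the outside.

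\begin{thm}\label{thm:family}
For $g\geq1$, $\Psi$ is a Simon--Smith family of genus at most $g$, and:
\begin{enumerate}
\item $\fg(\Psi(z))=0$ if $a\notin\inte A$.
\item\label{item:generate} If $a\in A$ and $\Psi(z)\neq\emptyset$, every 1-cycle in the outside is homologous there to $\delta_J$ for some admissible $J$.
\item\label{item:top} For $z\in X_g$ the holes are non-empty and have disjoint closures. The restriction of $\Psi$ to the open set $X_g$ is a continuous map into $\cM_g$.
\item\label{item:sweep} Along the loop $\{a_2=0,\ a'=0\}\subset\RP^5$, the sets $S(z)$ are the level sets of $x_4$ together with the poles. In particular $\lambda$ is non-zero on the factor $\RP^5$.
\end{enumerate}
\end{thm}

\begin{prop}\label{prop:braid}
Let $g\geq2$. Suppose a complex $D$ maps into $X_g$ in such a way that $\Psi$ is null-homotopic on $D$ and $p_1-p_g\in\C$ is real and positive on $D$. Then the maps $R:D\to G$ and $\arg(p_k-p_g):D\to S^1$, for $2\leq k\leq g-1$, are null-homotopic.
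\end{prop}

These are proved in \S\ref{sect:family} and \S\ref{sect:braid}. Theorem \ref{thm:topo} is the case $G=SO(4)$ of the next statement, whose proof takes up the rest of this section. Put $n(SO(3))=g+2$ and $n(SO(4))=g+3$.

\begin{thm}\label{thm:cover}
Let $g\geq2$ and let $H$ be a deformation of $\Psi$ via pinch-off processes. Suppose $K=\{z:\fg(H(1,z))=g\}$ is covered by open sets $U_1,\dots,U_m\subset X_g$ on each of which $\Psi$ is null-homotopic. Then $m\geq n(G)$.
\end{thm}

\subsection{Measuring the surviving cycles}
Let $K_1=\{z:\fg(H(1,z))\geq1\}$. This set is open, and on it $a\in\inte A$ and $\Psi(z)\neq\emptyset$. For an inside cycle $\gamma$ disjoint from $m_0\cup m_k$, put $n_k(\gamma)=\lk(\gamma,m_0+m_k)$. For $1\leq k\leq g$ we define two subsets of $K_1$.
\begin{itemize}
\item $z\in I_k$ if $p_k$ is defined and some surviving inside cycle $\gamma$, disjoint from $m_0,\dots,m_k$, has $n_1(\gamma)=\dots=n_{k-1}(\gamma)=0$ and $n_k(\gamma)=1$.
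\item $z\in O_k$ if $\delta_J$ survives for some admissible $J$ with $\min(J\setminus\{0\})=k$.
\end{itemize}
These sets are open. Indeed, survival and admissibility are open conditions, and a small motion of the meridians changes neither the numbers $n_j(\gamma)$ nor the homology class of $\delta_J$.

\begin{lem}\label{lem:IO}
We have $\bigcup_kI_k=\bigcup_kO_k=K_1$ and $\bigcap_k(I_k\cap O_k)\subset K$.
\end{lem}

\begin{proof}
Since $|J|$ is even,
\begin{equation}\label{eq:link}
\lk(\gamma,\delta_J)=\sum_{j\in J\setminus\{0\}}n_j(\gamma).
\end{equation}
Let $z\in K_1$. By Lemma \ref{lem:survive} and Theorem \ref{thm:family}\eqref{item:generate}, some surviving inside cycle $\gamma$ has linking number $1$ with some surviving $\delta_J$. Then $J\setminus\{0\}\neq\emptyset$, so $z$ lies in some $O_k$. Perturb $\gamma$ to miss all the meridians that are defined. By \eqref{eq:link} some $n_k(\gamma)$ equals $1$, and $z\in I_k$ for the least such $k$.

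Now suppose $z$ lies in all $I_k$ and all $O_k$, with witnesses $\gamma_k$ and $J_k$. Then every hole is non-empty, so all meridians lie in the outside. The matrices $(n_j(\gamma_k))$ and $(\mathbf 1_{J_k}(j))$, with $1\leq j,k\leq g$, are triangular with ones on the diagonal. By \eqref{eq:link}, the matrix $(\lk(\gamma_k,\delta_{J_l}))$ is invertible. So $z\in K$ by Lemma \ref{lem:survive}.
\end{proof}

\begin{lem}\label{lem:faces}
On $I_g$ we have $p_g\neq\infty$. Moreover, for $1\leq k\leq g-1$,
\[
p_k\neq\infty\text{ on }I_k,\qquad p_k\neq p_g\text{ on }I_g,\qquad \rho_k\neq0\text{ on }O_k,\qquad \rho_k\neq1\text{ on }O_g .
\]
\end{lem}

\begin{proof}
If $p_j=\infty$ then $n_j=0$, and if $p_k=p_g$ then $n_k=n_g$. This gives the claims about $I_k$ and $I_g$. If $\rho_k=0$, then $E_k=\emptyset$ by \eqref{eq:extreme}, so $z\notin O_k$. On $O_g$ the set $\{0,g\}$ is admissible, so $E_0\neq\emptyset$. Hence $|\ell|<2$ and $u_k=\rho_k$. If $\rho_k=1$ we would get $E_k=S^2$ and $\Psi(z)=\emptyset$, which is impossible on $K_1$.
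\end{proof}

By Proposition \ref{prop:five} applied to $H(1,\cdot)$, there is an open set $W\supset X\setminus K_1$ with $\lambda^5|_W=0$. By Lemma \ref{lem:IO}, we can choose continuous functions $\alpha_k,\beta_k\geq0$ on $X$, compactly supported in $I_k$ and $O_k$ respectively, such that $\sum_k\alpha_k$ and $\sum_k\beta_k$ are positive on the compact set $X\setminus W$. Let
\[
Z=\{\alpha_1=\dots=\alpha_g\}\cap\{\beta_1=\dots=\beta_g\}.
\]
At a point of $Z\setminus W$ all these functions are positive. So Lemma \ref{lem:IO} gives
\begin{equation}\label{eq:Z}
Z\subset W\cup K\subset W\cup U_1\cup\dots\cup U_m .
\end{equation}

\subsection{Solving the equations}
We use a parametrized form of the Poincar\'e--Miranda theorem, proved in Appendix \ref{app:miranda}.

\begin{lem}\label{lem:miranda}
Let $B$ be a complex and let $F:B\times[0,1]^d\to\R^d$ be continuous. Suppose that, for each $i$, $F_i\leq0$ where the $i$-th coordinate of the cube is $0$, and $F_i\geq0$ where it is $1$. Then $H^*(B)\to H^*(U)$ is injective for every open set $U\supset F^{-1}(0)$.
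\end{lem}

By Lemma \ref{lem:faces}, the support of $\alpha_g$ projects to a compact subset of the open set $\{a\in\inte A:v\neq0,\ p_g\neq\infty\}\subset\RP^5$. Let $\zeta:\RP^5\to[0,1]$ be continuous, equal to $1$ on that projection, and compactly supported in that open set. Put
\[
B=G\times T^{g-2}\times\RP^5,\qquad Y=B\times[0,1]^{2g-2}.
\]
Write $\theta_2,\dots,\theta_{g-1}$ for the angles on $T^{g-2}$, set $\theta_1=0$, and write $(b_k,\rho_k)_{1\leq k\leq g-1}$ for the coordinates of the cube. Define $\iota:Y\to X$ by keeping $R$, $a$ and the $\rho_k$, and setting
\[
p_k=p_g+e^{i\theta_k}\Big(\frac1{\zeta(a)b_k}-1\Big),\qquad\text{with }p_k=\infty\text{ when }\zeta(a)b_k=0 .
\]
This map is continuous, since $p_g$ is bounded in $\C$ on the support of $\zeta$.

Consider $F=(\alpha_k-\alpha_g,\ \beta_k-\beta_g)_{1\leq k\leq g-1}\circ\iota$. Lemma \ref{lem:faces} shows the following.
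\begin{itemize}
\item If $b_k=0$, then $p_k=\infty$, so $\alpha_k=0$.
\item If $b_k=1$, then either $\zeta(a)<1$ or $p_k=p_g$. In both cases $\alpha_g=0$.
\item If $\rho_k=0$, then $\beta_k=0$. If $\rho_k=1$, then $\beta_g=0$.
\end{itemize}
So Lemma \ref{lem:miranda} applies. By \eqref{eq:Z}, the map $H^*(B)\to H^*(U)$ is injective for
\[
U=\iota^{-1}(W)\cup\iota^{-1}(U_1)\cup\dots\cup\iota^{-1}(U_m).
\]

\subsection{The cup-length}
We have $SO(3)\cong\RP^3$ and $SO(4)\cong S^3\times\RP^3$ as manifolds. Hence the top class of $G\times T^{g-2}$ is a product $e_1\cdots e_n$ of $n=n(G)-1$ classes of positive degree. By Theorem \ref{thm:family}\eqref{item:sweep}, $\iota^*\lambda$ is the generator of $H^1(\RP^5)$ plus a class from $G$. Therefore
\begin{equation}\label{eq:product}
(\iota^*\lambda)^5\,e_1\cdots e_n\neq0\quad\text{in }H^*(U).
\end{equation}

On $\iota^{-1}(U_i)$ the points $p_0,\dots,p_g$ are distinct, so $\arg(p_k-p_g)=\theta_k$. By Proposition \ref{prop:braid}, the projection to $G\times T^{g-2}$ is null-homotopic on every complex that maps into $\iota^{-1}(U_i)$. So every $e_j$ vanishes on $\iota^{-1}(U_i)$. Also $(\iota^*\lambda)^5$ vanishes on $\iota^{-1}(W)$.

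If classes vanish on given open sets, then their product vanishes on the union. Thus $m\leq n$ would contradict \eqref{eq:product}. This proves Theorems \ref{thm:cover} and \ref{thm:topo}.\qed

\section{Proof of Theorem \ref{thm:minimal}}\label{sect:minimal}

\subsection{Counting minimal surfaces}

\begin{prop}\label{prop:count}
Let $g\geq2$, let $\bg$ have positive Ricci curvature, and let $\Psi$ be defined with any choice of $G$ and weight. Suppose that $L'<L$, and that all level sets of $x_4$ and all members of $\Psi|_{X_g}$ have area at most $L'$. Then there are at least $n(G)$ embedded minimal surfaces of genus $g$ and area at most $L$.
\end{prop}

\begin{proof}
We may assume that there are finitely many. Choose a subcomplex $X'\subset\{\area\Psi\leq L\}$ whose interior contains $\{\area\Psi\leq L'\}$. By Theorem \ref{thm:family}\eqref{item:sweep}, $\Psi|_{X'}$ contains a 1-sweepout. Apply Theorem \ref{thm:minmax} to $\Psi|_{X'}$, with $r$ so small that Proposition \ref{prop:smooth} holds for each of $\Gamma_1,\dots,\Gamma_m$.

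The genus does not increase under $H$, so $D_i\subset X_g$. By Proposition \ref{prop:smooth}, $\Psi$ is null-homotopic on $D_i$. It is then null-homotopic on an open neighborhood $U_i\subset X_g$ that deformation retracts to $D_i$.

As in \cite[Theorem 2.10]{Chu25}, we extend the deformation by a cut-off. Let $\eta:X\to[0,1]$ be continuous, supported in $\inte X'$, and equal to $1$ on $\{\area\Psi\leq L'\}$. Put $\widetilde H(\tau,z)=H(\eta(z)\tau,z)$ on $X'$, and $\widetilde H(\tau,z)=\Psi(z)$ elsewhere. If $\widetilde H(1,z)$ has genus $g$, then $z\in X_g$. So $\eta(z)=1$, and $z$ lies in some $D_i$. Theorem \ref{thm:cover} now gives $m\geq n(G)$.
\end{proof}

With $G=SO(4)$ and $L$ large, this gives $g+3$ minimal surfaces of genus $g$.

\subsection{The area bound}
Take $G=SO(3)$ and normalize $\bg$ as in Theorem \ref{thm:foliation}. For $\varepsilon>0$ let $\Theta(x,t)=(x,\varepsilon t)$. This is the diffeomorphism of $S^3$ induced by $\operatorname{diag}(1,1,1,\varepsilon)$, and it permutes the level sets of $x_4$. The second assertion of Theorem \ref{thm:minimal} follows from Proposition \ref{prop:count} for the metric $\Theta^*\bg$, together with the next statement.

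\begin{prop}\label{prop:area}
For small $\varepsilon$ there is a weight such that $\sup_{z\in X_g}\area_\bg\Theta(\Psi(z))<2\sigma_1$.
\end{prop}

\begin{proof}
All constants below are independent of $\varepsilon$. Distances and integrals on $S^2$ are round unless stated otherwise. Let $\cA(u)=\int_{S^2}j(x,u,\nabla u)$ be the $\bg$-area of the graph of $u:S^2\to\R$. For constant functions we have $\cA(t)<\cA(0)=\sigma_1$ when $t\neq0$, and $\cA(t)\to0$ as $|t|\to\infty$. The coordinate map $S^2\times\R\to S^3$ has bounded first and second derivatives, so
\begin{equation}\label{eq:lip}
|j(x,t,V)-j(x,t',V')|\leq C(1+|V|)|t-t'|+C|V-V'| .
\end{equation}

\emph{An unstable direction that avoids the necks.}
Let $\nu$ be the unit normal of $\Sigma=\{t=0\}$, and put $\mu=1/|\bg(\partial_t,\nu)|$. Since $\Sigma$ is minimal, the second derivative of $\cA$ at $0$ in the direction $\mu\phi$ is
\[
\int_\Sigma|\nabla\phi|^2-\big(|\mathrm{II}|^2+\mathrm{Ric}(\nu,\nu)\big)\phi^2,
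\]
computed with $\bg$. This is negative for $\phi=1$. Let $\vartheta:[0,\pi]\to[0,1]$ be a smooth logarithmic cut-off, equal to $0$ on $[0,2r_0]$ and to $1$ on $[\sqrt{r_0},\pi]$. For $q\in(S^2)^{g+1}$ put
\[
\psi_q=\mu\prod_{k=0}^g\vartheta(\operatorname{dist}(\cdot,q_k)).
\]
As $r_0\to0$, the product tends to $1$ in $W^{1,2}$, uniformly in $q$. Fix $r_0$ so that the second derivative is negative in all the directions $\psi_q$. These directions form a compact set of smooth functions. By Taylor's formula there are $c_0,s_0,\kappa>0$ with
\begin{equation}\label{eq:taylor}
\cA(t+b\psi_q)+\cA(t-b\psi_q)\leq2\cA(t)-c_0b^2\qquad(|t|\leq2s_0,\ 0\leq b\leq\kappa).
\end{equation}

\emph{The weight.}
By compactness there is $\delta_0>0$ with the following property: if the $\varphi_k$-preimage of a closed round disc centered at $\varphi_k(p)$ has area at most $\delta_0$, then it lies in $B_{r_0}(p)$. On $X_g$ we have $1<|\ell|<2$ and $|c|<|v|$. Hence the compact set
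\[
X_{\rm small}=\{z\in\overline{X_g}:a\in A,\ |\varepsilon s|\leq s_0,\ \text{each }E_k\text{ has area at most }\delta_0\}
\]
lies in the open set
\[
\{z:a\in\inte A,\ v\neq0,\ |\varepsilon s|<2s_0,\ \{\ell_k\leq0\}\subset B_{r_0}(p_k)\text{ for all }k\}.
\]
Let $b:X\to[0,\kappa]$ be continuous, equal to $\kappa$ on $X_{\rm small}$, and compactly supported in this open set. With $f_0=\ell_0\cdots\ell_g$ and $q=(Rp_0,\dots,Rp_g)$, define
\[
\sqrt{w_z(x)}=1+\frac{b(z)\,\psi_q(Rx)}{\varepsilon\sqrt{f_0(x)}},
\]
where the fraction is taken to be $0$ if $b(z)=0$ or $\psi_q(Rx)=0$. This is a weight, because all $\ell_k$ are smooth and positive near the support of the numerator.

\emph{The estimate.}
For $z\in X_g$, the surface $\Theta(\Psi(z))$ consists of the graphs over $R\Omega$ of the two functions
\[
\varepsilon s\pm\big(b(z)\psi_q+\varepsilon\sqrt{f_0}\circ R^{-1}\big).
\]
The quantities $\sup_\Omega f_0$ and $\int_\Omega|\nabla\sqrt{f_0}|$ are uniformly bounded on $X_g$; see \S\ref{sect:areacont}. By \eqref{eq:lip}, dropping the term $\varepsilon\sqrt{f_0}$ changes the area by at most $C\varepsilon$. The function $b(z)\psi_q$ vanishes on the rotated holes. So \eqref{eq:taylor} gives
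\[
\area_\bg\Theta(\Psi(z))\leq2\cA(\varepsilon s)-c_0b(z)^2-2\sum_k\area_\bg\big(RE_k\times\{\varepsilon s\}\big)+C\varepsilon .
\]
There are three cases.
\begin{itemize}
\item If $|\varepsilon s|\geq s_0$, then $\cA(\varepsilon s)\leq\sup_{|t|\geq s_0}\cA(t)<\sigma_1$.
\item If $|\varepsilon s|\leq s_0$ and some hole has area at least $\delta_0$, then the sum has a positive lower bound.
\item Otherwise $z\in X_{\rm small}$ and $b(z)=\kappa$.
\end{itemize}
In each case the area is at most $2\sigma_1-c_1+C\varepsilon$ for a constant $c_1>0$. It remains to take $\varepsilon<c_1/C$.
\end{proof}

This completes the proof of Theorem \ref{thm:minimal}.

\begin{rmk}
Proposition \ref{prop:area} also holds for $g=1$. In that case Proposition \ref{prop:five} shows that $\Psi$ cannot be deformed to genus $0$. The cut-off argument in Proposition \ref{prop:count} then gives a minimal torus of area less than $2\sigma_1$. So the area inequality of \cite[Theorem 1.2]{Chu25} can be made strict in every genus.
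\end{rmk}

\section{Proof of Theorem \ref{thm:family}}\label{sect:family}

The rotation plays no role here, so we study $S(z)$.

\subsection{The surfaces \eqref{eq:offA}}
Their equation has the form $q(t)+a'\cdot x=0$. If $a'=0$, then $q$ is a non-zero polynomial of degree at most $2$. It has no double root, since that would mean $\ell=0$. So the zero set is regular and consists of at most two spheres.

If $a'\neq0$, a singular zero must satisfy $x=\pm a'/|a'|$ and $q(t)=\mp|a'|$. By the choice of $\omega$, the function $q$ is not identically $\pm|a'|$. Hence there are at most $8$ singular zeros. Away from $x=\pm a'/|a'|$, the zero set is a union of circles over $\{t:|q(t)|<|a'|\}$, and only finitely many zeros have $x=\pm a'/|a'|$. So it is a union of annuli and finitely many points, and its genus is $0$.

Let $P(z)$ consist of the singular zeros, together with the poles when $a_2=0$. The sign of the equation defines the two sides, and the implicit function theorem gives smooth convergence off $P(z)$. The same discussion applies when $|\ell|=3$. This proves (1). Item \eqref{item:sweep} is immediate from \eqref{eq:offA}.

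\subsection{The surfaces \eqref{eq:inA}}
If $|\ell|<3/2$, then $E_0=S^2$ and the surface is empty. Otherwise the zero set of each $\ell_k$ is empty, a point, or the $\varphi_k$-preimage of a round circle.

For even $n\geq2$, the two components of $h^n$ have degrees $3^{n-1}$ and $3^n$. So $h^n$ pulls back the equation of a line or circle in $\R^2$ to a polynomial of degree $3^{n-1}$, $3^n$ or $2\cdot3^n$. For $n=0$ the degree is $1$ or $2$. These polynomials are irreducible, because $h$ is an automorphism, and different even $n$ give different degrees. By B\'ezout's theorem, the zero sets of $\ell_j$ and $\ell_k$ meet in a bounded number of points when $j\neq k$.

Let $P_0\subset S^2$ consist of these intersection points, the isolated zeros of the $\ell_k$, and $\infty$. Let $P(z)$ be the set of points of $S(z)$ over $P_0$. Near a point of $\Omega\setminus P_0$, all the $\ell_k$ are smooth, and all but at most one are positive. If one of them vanishes there, its differential does not. So near each point of $S(z)\setminus P(z)$, and for all nearby parameters, the surface is the regular zero set of $(t-s)^2-f$. This gives smooth convergence off $P(z)$. It also shows that these points, and hence all non-isolated points of $S(z)$, lie in the boundary of both the inside and the outside.

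\subsection{Closedness and continuity of area}\label{sect:areacont}
The family is closed over $S^2\times\R$, because its defining functions are continuous, and because the surfaces leave every compact subset of $S^2\times\R$ as $a\to o$. Near a parameter with $a_2\neq0$ the surfaces stay away from the poles, and for $a_2=0$ the poles are included. So the family is closed.

Suppose first that $w\equiv1$. Then the sets $S(z)\subset\R^4$ are semialgebraic, of dimension at most $2$ and of bounded complexity. By the Cauchy--Crofton formula, such sets have area at most $Cr^2$ in every ball of radius $r$; see \cite[Chapter 5]{YC04}. Together with smooth convergence off $P(z)$, this shows that the area is finite and continuous. A general weight changes $S(z)$ by the diffeomorphism $(x,t)\mapsto(x,s+\sqrt{w_z(x)}\,(t-s))$, which depends continuously on $z$. Thus $\Psi$ is a Simon--Smith family.

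The graphs of $\sqrt{\ell_0\cdots\ell_g}$ over $\Omega$ are also semialgebraic of bounded complexity, and they lie in a fixed bounded subset of $S^2\times\R\subset\R^4$. So their areas are bounded. This gives the bounds used in Proposition \ref{prop:area}.

\subsection{The genus}
Let $a\in A$ and $E=\bigcup_kE_k$. Extend $\sqrt f$ from $\Omega$ to $S^2$ by zero; the extension is continuous. The outside is the union of the two open sets
\[
\{\pm(t-s)>\sqrt f\,\}\cup(E\times\R)\cup\{(0,0,0,\pm1)\}.
\]
Each contracts to its pole along the meridians, and their intersection is $E\times\R$. By the Mayer--Vietoris sequence, $H_1$ of the outside is isomorphic to $\widetilde H_0(E)$, with $\delta_J$ corresponding to $\sum_{j\in J}p_j$. Since the holes are connected, this proves \eqref{item:generate}.

The genus is the rank of the linking form, so it is at most $\dim\widetilde H_0(E)\leq g$. Suppose that it equals $g$. Then the $g+1$ holes are non-empty and disjoint, and every non-zero outside class links some inside cycle. If $\overline{E_j}$ met $\overline{E_k}$ for some $j\neq k$, we could join $p_j$ to $p_k$ by a path in $\overline{E_j}\cup\overline{E_k}$. The meridians over this path would form a 2-chain that misses the inside and has boundary $m_j+m_k$, which is a contradiction.

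So the closed holes are disjoint discs, and $\infty\in E_0$. It follows that $P(z)=\emptyset$, and that $S(z)$ is the smooth double of a sphere with $g+1$ holes. This proves \eqref{item:top}.\qed

\section{Proof of Proposition \ref{prop:braid}}\label{sect:braid}

We may assume that $D$ is connected. By Theorem \ref{thm:family}\eqref{item:top}, $\mathbf p=(p_1,\dots,p_g)$ maps $D$ to the space of $g$ distinct ordered points in $\C$. This space is aspherical \cite{FN62}, and its fundamental group is the pure braid group.

\subsection{The positions of the necks}
Take a loop in $D$. Since $\Psi$ is null-homotopic, the surfaces $\Psi(z)$ form a trivial bundle over the loop. The surfaces $S(z)=R^{-1}\Psi(z)$ form an isomorphic bundle. The projection $(x,t)\mapsto x$ maps it fiberwise to the bundle with fibers $\C\setminus\{p_1,\dots,p_g\}$. On each fiber this map is surjective on $\pi_1$, because the upper sheet of $S(z)$ maps homeomorphically onto $\Omega$. Hence the braid traced by $\mathbf p$ acts on the free group $\pi_1(\C\setminus\{p_1,\dots,p_g\})=\langle y_1,\dots,y_g\rangle$ by an inner automorphism.

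The action of the braid group on this free group is faithful and fixes $y_1\cdots y_g$ \cite{Art47}. The centralizer of $y_1\cdots y_g$ is the cyclic group that it generates, and conjugation by $y_1\cdots y_g$ is the action of a full twist. So our braid is a power of the full twist. A full twist makes $p_1-p_g$ wind once around $0$, whereas $p_1-p_g>0$ on $D$. The braid is therefore trivial.

By asphericity, $\mathbf p$ is null-homotopic. Hence so are the maps $\arg(p_k-p_g)$.

\subsection{The rotation}
On $X_g$, each $\ell_k$ is a positive multiple of $\cos r_k-\varphi_k(p_k)\cdot\varphi_k(x)$ for some $r_k\in(0,\pi)$. Absorb these multiples into $w$. Formula \eqref{eq:inA} defines a member of $\cM_g$ for arbitrary data $(s,w,\mathbf p,r_0,\dots,r_g)$ whose closed holes are disjoint, and it depends continuously on these data.

Deform $s$ to $0$ and $w$ to $1$. Then decrease all the $r_k$ to a common small constant. If this constant is small enough, the closed holes stay disjoint during the null-homotopy of $\mathbf p$. So $z\mapsto S(z)$ is homotopic to a constant $S_0\in\cM_g$. It follows that $z\mapsto R(z)S_0$ is homotopic to $\Psi$, and is therefore null-homotopic.

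By homotopy lifting, the map $z\mapsto R(z)|_{S_0}\in\Emb(S_0,S^3)$ is homotopic to a map into one fiber. The components of a fiber are contractible, so this map is null-homotopic.

Fix $x_0\in S_0$ and a basis $V_1,V_2$ of $T_{x_0}S_0$. For an embedding $e$, apply the Gram--Schmidt process to $e(x_0),de(V_1),de(V_2)$, and complete the result to a positive orthonormal basis of $\R^4$. This defines a continuous map $\Emb(S_0,S^3)\to SO(4)$. It sends $R|_{S_0}$ to $RR_0$ for a fixed $R_0$. Thus $R$ is null-homotopic in $SO(4)$. Since $SO(3)$ is a retract of $SO(4)\cong S^3\times SO(3)$, it is null-homotopic in $G$.\qed

\section{Proof of Proposition \ref{prop:smooth}}\label{sect:smooth}

The plan is to keep a genus $g$ piece of each singular surface and to close it up with discs. The discs can be chosen continuously because the space of choices is weakly contractible.

Let $N_d$ be the open $d$-neighborhood of $\Gamma$. Fix $\delta>0$ such that $N=\overline{N_{3\delta}}\cong\Gamma\times[-1,1]$ is a tubular neighborhood. Write $\cM(S^3)=\cM_g$, and let $\cM(N)$ consist of the members of $\cM_g$ that lie in $\inte N$ and are $\pi_1$-injective there. By Theorem \ref{thm:hatcher}(2), it suffices to homotope $\Phi$ into $\cM(N)$.

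\subsection{Closing up with discs}

\begin{lem}\label{lem:cap}
Let $M$ be $S^3$ or $N$, and let $C$ be a compact connected subsurface of genus $g$ of some $S_0\in\cM(M)$. Then $\{S\in\cM(M):C\subset S\}$ is weakly contractible.
\end{lem}

\begin{proof}
For every $S$ in this space, $S\setminus\inte C$ is a union of discs, because $C$ is connected and carries all the genus. If $\partial C=\emptyset$ the space is a point, so assume $\partial C\neq\emptyset$.

Consider a compact family of such surfaces $S$. In a fixed neighborhood of $C$ they are graphs over $S_0$ of functions that vanish on $C$. By cutting off these functions, we deform the family until all its members agree with $S_0$ near a closed regular neighborhood $V$ of $C$, chosen so that $S_0\cap V$ is $C$ with a collar attached. What remains is a family of systems of disjoint properly embedded discs in $M'=M\setminus\inte V$, with fixed boundaries.

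The manifold $M'$ is irreducible. If $M=S^3$, a sphere in $M'$ bounds two balls in $S^3$, and one of them misses the connected set $V$. If $M=N$, a sphere in $M'$ bounds a ball in $N$. This ball cannot contain $V$, since $\pi_1(C)$ surjects onto $\pi_1(S_0)$, which injects into $\pi_1(N)$.

Now apply Theorem \ref{thm:hatcher}(1) to one disc at a time. The space of systems fibers over the space of positions of the first disc. The fiber is the space of the remaining discs in $M'$ cut along the first, and cutting along a disc preserves irreducibility. So the family is null-homotopic.
\end{proof}

\subsection{Cores}
Put $B=[0,1]\times D$ and $B_i=\{i\}\times D$. For $y=(\tau,z)\in B$ let $\Xi(y)=H(\tau f(z),z)$. This is a Simon--Smith family of genus at most $g$.

Call a pair $(y,p)$ with $p\in\Xi(y)$ \emph{regular} if, in a neighborhood of $p$, the sets $\Xi(y')$ for $y'$ near $y$ are smooth graphs over a fixed disc and depend continuously on $y'$. (The $C^2$ topology suffices here.) This is an open condition, and for each $y$ it fails only on a finite set $P_y$.

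Let $T(y)=\Xi(y)\setminus P_y$ for $y\notin B_1$, and $T(y)=(\Xi(y)\setminus P_y)\cap N_\delta$ for $y\in B_1$. Since $B_1$ is closed, the pairs $(y,p)$ with $p\in T(y)$ still form an open subset of the total space of $\Xi$. A \emph{core} at $y$ is a compact connected subsurface of $T(y)$ of genus $g$. Since $\fg(\Xi(y))\leq g$,
\begin{equation}\label{eq:meet}
\text{any two compact subsurfaces of genus $g$ in $\Xi(y)\setminus P_y$ intersect.}
\end{equation}

\begin{lem}\label{lem:core}
If $r$ is small, depending only on $\Gamma$, then there is a core at every $y\in B$. Every core lies in a member of $\cM(S^3)$, and every core at $y\in B_1$ lies in a member of $\cM(N)$.
\end{lem}

\begin{proof}
First let $y\in B_1$ and $S=\Xi(y)$. Below, $o(1)$ denotes quantities that tend to $0$ with $r$, uniformly in $S$. By varifold closeness, $S\setminus N_{\delta/4}$ has area $o(1)$. By the coarea formula and Sard's theorem, each of the intervals $(\delta/2,\delta)$ and $(\delta,2\delta)$ contains a number $d$ such that $\partial N_d$ misses $P_y$ and meets $S$ transversally, in circles of total length $o(1)$. These circles bound discs in $\partial N_d$ of total area $o(1)$.

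Remove from $S\cap\overline{N_d}$ tiny disjoint open balls around the points of $P_y\cap N_d$, with boundaries transverse to $S$. This leaves a compact smooth surface $S_1$. Close it up with disjoint discs, innermost circles first. For the circles on the tiny spheres, use discs inside the balls. For the circles on $\partial N_d$, use parallel copies of the small discs, pushed just outside $N_d$. We obtain a closed embedded surface $S_2$ with $S_1\subset S_2\subset\inte N$.

The mod 2 cycle $S+S_2$ is the sum of a cycle of mass $o(1)$ and a cycle in the tiny balls. So the flat distance from $S_2$ to $\Gamma$ is $o(1)$. If $S_2$ were zero in $H_2(N)$, each of the two regions of $S^3$ bounded by the cycle $S_2+\Gamma$ would contain a component of $S^3\setminus N$. This is impossible for small $r$.

So some component $S_3$ of $S_2$ separates the two components of $\partial N$. Its projection to $\Gamma$ has degree $\pm1$, hence is surjective on $\pi_1$, and so $\fg(S_3)\geq g$. The subsurface $S_3\cap S_1$ of $S$ is $S_3$ with some discs removed. It is therefore connected and has the same genus as $S_3$. Thus $\fg(S_3)=g$. Surface groups are Hopfian, so $S_3\in\cM(N)$.

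Taking $d<\delta$, we see that $S_3\cap S_1$ is a core. Given any core $C$, take $d>\delta$ and choose the balls so small that $C\subset S_1$. Then $C\subset S_3$ by \eqref{eq:meet}.

Now let $y=(\tau,z)$ with $\tau<1$. Follow a core at $(1,z)$ backward along the pinch-off process. After finitely many small discs are deleted from it, it can be carried back through each isotopy, neck-pinch and shrinking. Indeed, the only smooth points that these operations create are the centers of the discs into which a double cone splits. Deleting further small discs to avoid $P_y$ gives a core at $y$.

Finally, given any core $C$ at $y$, remove from $\Xi(y)$ tiny balls around $P_y$ that miss $C$, and close up with discs inside them. The component that contains $C$ has genus $g$, so it lies in $\cM(S^3)$.
\end{proof}

By \eqref{eq:meet}, all cores at $y$ lie in one component $T^*(y)$ of $T(y)$. Every compact subset of $T^*(y)$ lies in the interior of a core. Put $\cT=\{(y,p):p\in T^*(y)\}$.

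If $C$ is a core at $y$, then for $y'$ near $y$ there is a small normal graph $C(y')\subset T(y')$ over $C$. It depends continuously on $y'$ and is a core at $y'$. If $\cC\subset\cT$ is compact and its slice $\cC(y)$ lies in $\inte C$, then $\cC(y')\subset C(y')$ for $y'$ near $y$. We conclude:
\begin{itemize}
\item[$(*)$] For every compact $\cC\subset\cT$, each point of $B$ has a neighborhood over which there is a continuous family of cores containing the slices of $\cC$.
\end{itemize}

\subsection{A continuous choice}
We prove the following claim by induction on $n$.

\medskip
\noindent\emph{Let $B$ be triangulated with $B_0$ and $B_1$ as subcomplexes. Let $B'$ be a subcomplex of dimension at most $n$, and let $\cC\subset\cT$ be compact. Then there is a continuous map $\widehat\Xi:B'\to\cM_g$ such that $\cC(y)\subset\widehat\Xi(y)$ for all $y\in B'$, $\widehat\Xi=\Xi$ on $B'\cap B_0$, and $\widehat\Xi(B'\cap B_1)\subset\cM(N)$.}
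\medskip

The case $B'=\emptyset$ starts the induction. By $(*)$, we can subdivide so that every $n$-simplex $\Delta$ of $B'$ carries a continuous family of cores $C_\Delta(y)\supset\cC(y)$. Let $\cC'$ be the union of $\cC$ and the compact sets $\{(y,p):y\in\Delta,\ p\in C_\Delta(y)\}$. Apply the inductive hypothesis to $\cC'$ and the $(n-1)$-skeleton of $B'$. Then $\widehat\Xi(y)\supset C_\Delta(y)$ for $y\in\partial\Delta$, and it remains to extend $\widehat\Xi$ over each $\Delta$.

If $\Delta\subset B_0$, set $\widehat\Xi=\Xi$ there. Otherwise let $M=N$ if $\Delta\subset B_1$, and $M=S^3$ if not. By isotopy extension, there is a continuous family of diffeomorphisms over $\Delta$, supported in $\inte M$, that carries each $C_\Delta(y)$ to one fixed core $C$. It turns $\widehat\Xi|_{\partial\Delta}$ into a map to $\{S\in\cM(M):C\subset S\}$. This space is non-empty by Lemma \ref{lem:core} and weakly contractible by Lemma \ref{lem:cap}. So the map extends over $\Delta$. Undoing the diffeomorphisms completes the induction.

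With $B'=B$ and $\cC=\emptyset$, the claim gives a homotopy from $\Phi$ to a map into $\cM(N)$. This proves Proposition \ref{prop:smooth}.\qed

\appendix
\section{Proof of Lemma \ref{lem:miranda}}\label{app:miranda}

Let $Y=B\times[0,1]^d$ and $Y_\partial=B\times\partial[0,1]^d$. Let $F^0:Y\to\R^d$ be the cube coordinate minus $(\frac12,\dots,\frac12)$. For small $\eta>0$, the zero set $Z'$ of $F'=F+\eta F^0$ still lies in $U$. On each face of the cube, the corresponding components of $F'$ and $F^0$ are non-zero and have the same sign. So $F'$ and $F^0$ are linearly homotopic as maps $(Y,Y_\partial)\to(\R^d,\R^d\setminus0)$.

Let $\mu\in H^d(Y,Y\setminus Z')$ be the pullback under $F'$ of the generator of $H^d(\R^d,\R^d\setminus0)$. Its image in $H^d(Y,Y_\partial)$ is then the Thom class of $Y\to B$. Suppose $u\in H^*(B)=H^*(Y)$ vanishes on $U$. It lifts to a class $\tilde u\in H^*(Y,U)$, and
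\[
\tilde u\smile\mu\in H^*\big(Y,U\cup(Y\setminus Z')\big)=0 .
\]
So the product of $u$ with the Thom class is zero. By the Thom isomorphism, $u=0$.\qed

\end{document}
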